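# Rates of convergence and efficiency for independent component analysis via log-concave maximum likelihood

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Independent Component Analysis (ICA), an unknown non-singular matrix transforms the observed random vector into one with independent components. Samworth and Yuan (2012) estimated this matrix and the source distributions by maximising the likelihood over log-concave marginals, and proved consistency whether or not the sources are log-concave. We obtain rates of convergence under the same hypotheses. If the sources have finite variances, the estimated unmixing matrix is $\sqrt n$-consistent, with no smoothness or shape assumption. A row whose source has a hard edge, such as a uniform or exponential source, then converges at rate $n^{-1}$. If the sources are log-concave with finite Fisher information, the estimator is asymptotically normal and efficient, and the likelihood ratio statistic has a chi-squared limit.

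## 1 Introduction

Independent Component Analysis (ICA) is a standard tool for separating mixed signals. The data $\mathbf x_1,\dots,\mathbf x_n$ are independent copies of a random vector $X\in\mathbb R^d$, $d\ge2$, such that $S=W^0X$ has independent components for some unknown non-singular *unmixing matrix* $W^0$. If none of the source distributions $P_1,\dots,P_d$ is a point mass and at most one is Gaussian, then $W^0$ is identifiable up to the order and scale of its rows (Comon, 1994; Eriksson and Koivunen, 2004). Samworth and Yuan (2012) proposed maximising
$$
\ell^n(W,f_1,\dots,f_d)=\log|\det W|+\frac1n\sum_{i=1}^n\sum_{j=1}^d\log f_j(w_j^{\sf T}\mathbf x_i)\tag{1}
$$
over non-singular $W=(w_1,\dots,w_d)^{\sf T}$ and log-concave densities $f_1,\dots,f_d$. This involves no tuning parameter. Their main theorem shows that it is consistent in every identifiable model with finite means, but gives no rate of convergence.

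Rates are known for other procedures. Samarov and Tsybakov (2004) and Chen and Bickel (2005) studied $\sqrt n$-consistent estimators, and Auddy and Yuan (2023) determined the effect of dimension for sources with non-zero excess kurtosis. Wasserstein contrasts have been analysed by Jha, Besserve and Buchholz (2026) and Laplante, Ambroise and Humbert (2026). The signed-rank estimators of Ilmonen and Paindaveine (2011) are efficient at pre-specified symmetric densities. Chen and Bickel (2006) attained efficiency with unknown, not necessarily log-concave, densities. They use a tuned spline sieve and impose conditions on the third derivatives of the score functions.

Less is known about log-concave likelihood methods. Barber and Samworth (2021) showed that the log-concave projection is locally Hölder continuous with sharp exponent $1/4$. Kubal, Campbell and Robeva (2024) noted the absence of rates for (1), and analysed instead a two-stage density estimator for orthogonal $W^0$. Up to logarithms, their squared Hellinger rate is $n^{-1/4}$, improving to $n^{-1/2}$ under smoothness. In the related symmetric location model, Laha (2021) proved efficiency of truncated one-step estimators when the score is Lipschitz, but not of the maximum likelihood estimator. In regression, Feng, Kao, Xu and Samworth (2024) obtained asymptotic normality by replacing the likelihood with kernel-based score matching.

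In this paper, we show that the maximiser of (1) is $\sqrt n$-consistent in every identifiable model with finite variances. The sources may be discrete or multimodal, and no kurtosis condition is needed. Each estimated marginal is then within $O_p(n^{-1/2})$, in total variation, of the estimator that uses the true $W^0$. With finite means alone, we obtain a rate that depends on the tails. Irregular sources give faster rates; in symmetric location and regression models, such adaptation has been achieved by estimators built for the purpose (Kao, Xu and Zhang, 2024; Compton and Schramm, 2026). Finally, for log-concave sources, the estimator is efficient as soon as the Fisher informations are finite. To our knowledge, these are the first rates and the first limit distribution for this estimator.

The central question is how the maximised log-concave likelihood of a fixed univariate sample changes when independent noise is added to it. Section 2 gives a bound whose constants do not depend on the sample. Section 3 applies it to ICA, and Section 4 contains the proofs.

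## 2 Log-concave projections of perturbed samples

### 2.1 Notation and overview

Let $\mathcal P_1$ be the set of non-degenerate distributions on $\mathbb R$ with finite mean, and let $\mathcal F_1$ be the set of upper semi-continuous log-concave densities. For $P\in\mathcal P_1$, the *log-concave projection* $\psi^*(P)$ is the unique maximiser of $\int\log f\,dP$ over $\mathcal F_1$ (Dümbgen, Samworth and Schuhmacher, 2011, Theorem 2.2). For a non-constant $z\in\mathbb R^n$, let $f_z$ be the projection of its empirical distribution, and put
$$
H(z)=-\frac1n\sum_{i=1}^n\log f_z(z_i).
$$
We set $H(z)=-\infty$ for constant $z$. We write $h$ for differential entropy, and
$$
J(f)=\sup_{\phi\in C_c^\infty(\mathbb R)}\int(2\phi'-\phi^2)f
$$
for Fisher information. This equals $\int f'^2/f$ if $f$ is absolutely continuous, and is infinite otherwise (Huber, 1964, Theorem 3).

If $f\in\mathcal F_1$ has distribution function $F$, its density quantile function $I_f=f\circ F^{-1}$ is positive and concave on $(0,1)$ (Bobkov, 1996, Proposition A.1), and $(F^{-1})'=1/I_f$. With $\bar u=\min(u,1-u)$, define
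$$
\lambda_f(u)=\frac{I_f(u)}{\bar u},\qquad \Lambda_f(r)=\int_0^1\min\{1,r\lambda_f(u)\}^2\,du,\qquad \Omega(f,g)=\int_0^1\Bigl|\log\frac{I_g}{I_f}\Bigr|.
$$
By concavity, $\lambda_f$ is non-increasing on $(0,1/2]$ and non-decreasing on $[1/2,1)$, and
$$
\frac{I_f(v)}{I_f(u)}\le\max\Bigl(\frac vu,\frac{1-v}{1-u}\Bigr),\qquad |I_f'|\le\lambda_f,\qquad \|f\|_\infty\le2I_f(1/2).\tag{2}
$$
The function $\Lambda_f$ increases continuously from $0$ to $1$, strictly so while it is less than $1$. It satisfies $\Lambda_f(r)\le4r\|f\|_\infty$ and $\Lambda_f(cr)\ge\min(1,c^2)\Lambda_f(r)$.

Let $\Gamma(u,v)=\min(u,v)-uv$, the Green function of $-d^2/du^2$ on $[0,1]$. For an integrable random variable $Z$ with distribution function $G$, and $u\in(0,1)$, put
$$
D_u(Z)=\min_b\mathbb E\{u(Z-b)+(b-Z)_+\}=u\,\mathbb EZ-\int_0^uG^{-1}=\int_{\mathbb R}\Gamma(u,G(x))\,dx.\tag{3}
$$
The identities follow by taking $b$ to be a $u$-quantile. We also apply $D_u$ to densities, and to vectors through their empirical distributions. It is the minimised check loss of Koenker and Bassett (1978), and its mixtures over $u$ are the rank dispersions of Jaeckel (1972).

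Our first result restates the known characterisation of $f_z$ in this notation. It is a form of the maximum entropy duality of Koenker and Mizera (2010).

**Proposition 1.** *Let $z\in\mathbb R^n$ be non-constant, with empirical distribution function $G$. Then $f_z$ has the same mean as $z$, and $D_u(f_z)\le D_u(z)$ for all $u$. Moreover, $I_{f_z}$ is piecewise affine, and*
$$
H(z)=h(f_z)=-\int_0^1\log I_{f_z},\qquad \int_{\min z}^{\max z}I_{f_z}(G(x))\,dx=1.
$$

This will let us turn lower bounds on $D_u(z)$ into lower bounds on $H(z)$. The same argument controls $\Omega$, which in turn controls total variation.

**Proposition 2.** *If $f_0,f_1\in\mathcal F_1$ have means $m_0,m_1$, then*
$$
\int|f_1-f_0|\le10\,\Omega(f_0,f_1)+2\|f_0\|_\infty|m_1-m_0|.
$$

### 2.2 Perturbations of a log-concave density

Let $V$ be a random vector in $\mathbb R^{d-1}$ with $\mathbb E\|V\|^2\le\sigma^2$, where $\sigma\ge1$. Fix $\epsilon\in(0,1/3)$, $K\ge1$ and a Borel set $\mathcal K\subseteq\{v:\|v\|\le K\}$ with $\mathbb P(V\in\mathcal K)\ge1-\epsilon$. Let $V^\circ$ have the conditional distribution of $V$ given $V\in\mathcal K$, and assume that its covariance matrix $\Sigma^\circ$ is positive definite. For $Y^*\sim f\in\mathcal F_1$ independent of $V^\circ$, let
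$$
\mathcal M_f(t)=h(Y^*+t^{\sf T}V^\circ)-h(Y^*),\qquad t\in\mathbb R^{d-1}.
$$
This is the mutual information between $t^{\sf T}V^\circ$ and $Y^*+t^{\sf T}V^\circ$.

**Proposition 3.**

1. *For all $f\in\mathcal F_1$ and all $t$, we have $\mathcal M_f(t)\ge c_0\Lambda_f(\|t\|)$, where $c_0=\lambda_{\min}(\Sigma^\circ)/(512K^2)$.*
2. *If $f_n,f\in\mathcal F_1$ satisfy $\int|f_n-f|\to0$, and $0\ne t_n\to0$, then $\liminf_n \mathcal M_{f_n}(t_n)/(t_n^{\sf T}\Sigma^\circ t_n)\ge J(f)/2$.*

### 2.3 Perturbations of an arbitrary sample

Now fix numbers $y_1\le\dots\le y_n$, not all equal. Let $V_1,\dots,V_n$ be independent copies of $V$, and write $y^t=(y_i+t^{\sf T}V_i)_{i=1}^n$. The symbols $I,\lambda,\Lambda,\mathcal M$ without subscripts refer to $f_y$. For $v\in(0,1)$, let $y(v)=y_{\lceil nv\rceil}$ and $V(v)=V_{\lceil nv\rceil}$. Put $\gamma(x)=e^{-x}-1+x$ for $x\ge0$. For $a\in(0,1/4]$, define
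$$
A=\int_{\bar u\ge a/4}\lambda(u)^2\,du,\qquad A_*=\int_{\bar u\ge a/4}(a/\bar u)^{1/8}\lambda(u)^2\,du\le2A.
$$

**Proposition 4.** *There is a function $\alpha$ on $(0,1)$, depending only on $y$ and $a$, with the following properties.*

1. *We have $\int\alpha=0$ and $|\alpha|\le\lambda$. The function $\alpha$ is constant on $(0,a/2)$ and on $(1-a/2,1)$, and $\alpha+I'$ is constant almost everywhere on $(a,1-a)$.*
2. *Let $\Xi=\int_0^1\alpha(v)V(v)\,dv$, and suppose that $r,L>0$ satisfy $r^2A\le La$. Put $\beta=\sigma r(A_*/n)^{1/2}/a$. With probability at least $1-C\beta$, simultaneously for all $\|t\|\le r$, the vector $y^t$ is non-constant and*
$$
H(y^t)-H(y)\ge(1-\epsilon)\mathcal M(t)+\frac\epsilon2\gamma\bigl(\Omega(f_y,f_{y^t})\bigr)+t^{\sf T}\Xi-6a.\tag{4}
$$
*Here $C$ depends only on $d,\epsilon,K$ and $L$.*

The parameter $a$ is the amount of probability ignored in each tail. Choosing it proportional to $\Lambda(r)$, and combining scales, gives the main result of this section.

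**Theorem 5.** *Let $1\le M\le n/(8\sigma^2)$. With probability at least $1-CM^{-1/2}$, simultaneously for all $t$ with $\Lambda(\|t\|)\le1/8$,*
$$
H(y^t)-H(y)\ge(1-2\epsilon)\mathcal M(t)+\frac\epsilon2\gamma\bigl(\Omega(f_y,f_{y^t})\bigr)-\frac{M\sigma^2}n.
$$
*The constant $C$ depends only on $d,\epsilon,K$ and $\lambda_{\min}(\Sigma^\circ)$.*

Although the density is refitted for every $t$, the remainder has order $1/n$, with no logarithmic factor. Since $y$ is arbitrary, the theorem applies equally under misspecification.

## 3 Asymptotic theory for the ICA estimator

### 3.1 Rates of convergence

Throughout this section, $d$ is fixed, $P_1,\dots,P_d\in\mathcal P_1$, and at most one $P_j$ is Gaussian. Under these hypotheses, Samworth and Yuan (2012, Theorem 5 and Corollary 7, in the arXiv numbering) proved that, almost surely, maximisers $(\hat W,\hat f_1,\dots,\hat f_d)$ of (1) exist for large $n$, and $\hat W\to W^0$ after its rows are permuted and rescaled. We take any sequence of maximisers, and choose the order and scale of the rows so that
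$$
\hat W=(\mathbf I+\hat\Theta)W^0,\qquad \hat\theta_{jj}=0\ \text{ for all } j,\qquad\hat\Theta\to0\ \text{ almost surely}.\tag{5}
$$
The $\hat f_j$ are permuted and rescaled accordingly, and probabilities are outer probabilities where necessary. The vector $\hat\theta_j=(\hat\theta_{jk})_{k\ne j}$ measures the contamination of the $j$th recovered source by the others.

Write $\mathbf s_i=(s_{i1},\dots,s_{id})^{\sf T}=W^0\mathbf x_i$ and $f_j^*=\psi^*(P_j)$. Let $\tilde f_j$ be the log-concave maximum likelihood estimator based on the unobserved sample $s_{1j},\dots,s_{nj}$. We say that $S_j$ has a *hard edge* if either $Y=S_j$ or $Y=-S_j$ satisfies
$$
\mathbb P(Y<x_0)=0\quad\text{and}\quad\liminf_{x\downarrow0}x^{-1}\mathbb P(Y\le x_0+x)>0
$$
for some $x_0\in\mathbb R$.

**Theorem 6.** *Let $b_n\to\infty$ satisfy $n\mathbb P(\|S\|>b_n)\to0$, and put $\nu_n^2=n^{-1}\mathbb E\min(\|S\|^2,b_n^2)$. Then, for each $j$:*

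1. *$\|\hat\theta_j\|=O_p(\nu_n)$ and $\int|\hat f_j-\tilde f_j|=O_p(\nu_n)$.*
2. *If $J(f_j^*)=\infty$, then $\|\hat\theta_j\|=o_p(\nu_n)$.*
3. *If $S_j$ has a hard edge, then $\|\hat\theta_j\|=O_p(\nu_n^2)$.*

*In particular, if $\mathbb E\|S\|^2<\infty$, these statements hold with $\nu_n=n^{-1/2}$.*

The choice $b_n=n$ is always admissible and gives $\nu_n\to0$. If $\mathbb E\|S\|^p<\infty$ for some $p\in(1,2)$, then $b_n=n^{1/p}$ gives $\nu_n=o(n^{1/p-1})$. We do not claim that $\nu_n$ is sharp when a variance is infinite.

For the distributions simulated by Samworth and Yuan, the rate is $n^{-1}$ in the uniform, exponential and binomial cases, $n^{-1/2}$ for the normal mixture, and $(n^{-1}\log n)^{1/2}$ for $t_2$ sources. When the sources are log-concave, $\tilde f_j$ has Hellinger error $O_p(n^{-2/5})$ (Kim and Samworth, 2016). Part 1 then gives $\int|\hat f_j-f_j^*|=O_p(n^{-2/5})$ in every dimension $d$.

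### 3.2 Efficiency

Suppose now that each $P_j$ has a log-concave density $f_j$. Translating the data does not change $\hat W$, and the scale of the rows of $W^0$ is a convention. We may therefore assume that $\mathbb ES_j=0$ and $\mathbb ES_j^2=1$. Let $\varphi_j=-f_j'/f_j$ and $J_j=J(f_j)$, and for $j\ne k$ put
$$
\Delta_{jk}=\frac1{\sqrt n}\sum_{i=1}^n\varphi_j(s_{ij})s_{ik},\qquad \mathbf J_{jk}=\begin{pmatrix}J_j&1\\1&J_k\end{pmatrix}.
$$

**Theorem 7.** *Suppose that the sources are log-concave, at most one is Gaussian, and $J_1,\dots,J_d<\infty$. Then, for $j<k$,*
$$
\sqrt n\binom{\hat\theta_{jk}}{\hat\theta_{kj}}=-\mathbf J_{jk}^{-1}\binom{\Delta_{jk}}{\Delta_{kj}}+o_p(1)\ \stackrel d\to\ N_2(0,\mathbf J_{jk}^{-1}),
$$
*and different pairs are asymptotically independent. The estimator $\hat\Theta$ is asymptotically efficient, even in a parametric submodel in which the centred densities $f_1,\dots,f_d$ are known. Moreover,*
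$$
2n\bigl\{\ell^n(\hat W,\hat f_1,\dots,\hat f_d)-\ell^n(W^0,\tilde f_1,\dots,\tilde f_d)\bigr\}\stackrel d\to\chi^2_{d(d-1)}.
$$

The scores may be discontinuous, as for the Laplace density, or unbounded near a finite endpoint, as for gamma densities with shape greater than $2$. The last assertion gives confidence sets for the row directions of $W^0$ without estimating a score or an information matrix.

Both theorems concern global maximisers of (1) over all non-singular matrices. We do not treat the pre-whitened variant that Samworth and Yuan use for computation.

## 4 Proofs

**Proof of Proposition 1.** We use the following facts from Dümbgen and Rufibach (2009, Theorems 2.1 and 2.4) and Dümbgen, Samworth and Schuhmacher (2011, Theorem 2.7). If $P\in\mathcal P_1$ and $\psi^*(P)$ have distribution functions $G$ and $F$, then their means agree and
$$
\int_{-\infty}^x(G-F)\ge0\quad\text{for all }x.\tag{6}
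$$
If $P$ is the empirical distribution of $z$, there are data points $\min z=\tau_0<\dots<\tau_N=\max z$, called knots, at which equality holds in (6). The density $f_z$ vanishes outside $[\tau_0,\tau_N]$, and $\log f_z$ is affine on each $[\tau_k,\tau_{k+1}]$.

The comparison of $D_u(f_z)$ with $D_u(z)$ follows from (6) and the first expression in (3). Since the left side of (6) attains its minimum value zero at each knot,
$$
G(\tau_k-)\le F(\tau_k)\le G(\tau_k),\qquad\int_{\tau_k}^{\tau_{k+1}}(G-F)=0.\tag{7}
$$
Integration by parts gives $\int\log f_z\,d(G-F)=0$, so $H(z)=h(f_z)=-\int\log I_{f_z}$.

As $I_{f_z}'=(\log f_z)'\circ F^{-1}$, the function $I_{f_z}$ is affine on $[F(\tau_k),F(\tau_{k+1})]$. By (7), this interval contains $G(x)$ for $\tau_k<x<\tau_{k+1}$. Hence $I_{f_z}\circ G$ and $I_{f_z}\circ F=f_z$ have the same integral over $[\tau_k,\tau_{k+1}]$. Summing over $k$ completes the proof. $\square$

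**Proof of Proposition 2.** Write $\Omega=\Omega(f_0,f_1)$, and suppose first that both medians are zero. Let $\dot I=I_{f_1}-I_{f_0}$ and $I_s=I_{f_0}+s\dot I$ for $s\in[0,1]$. Define
$$
q_s(u)=\int_{1/2}^u\frac1{I_s},\qquad\Psi_s(u)=I_s(u)\int_{1/2}^u\frac{\dot I}{I_s^2},\qquad e_s=\int_0^1\frac{|\dot I|}{I_s}.
$$
Then $\partial_sq_s=-\Psi_sq_s'$ and $\int_0^1e_s\,ds=\Omega$.

For $v\le1/2$, the concave function $I_s$ is at most $2I_s(v)$ on $(0,v]$, so its variation there is at most $3I_s(v)$. The analogous bounds hold on $[v,1)$ for $v\ge1/2$. Hence $|\Psi_s|\le2e_s$ and, by Fubini's theorem, $\int|\Psi_s'|\le4e_s$. For smooth $\phi$ with $|\phi|\le1$ and small $\eta>0$, integration by parts gives
$$
\Bigl|\partial_s\int_\eta^{1-\eta}\phi\circ q_s\Bigr|=\Bigl|\int_\eta^{1-\eta}(\phi\circ q_s)'\,\Psi_s\Bigr|\le8e_s.
$$
Integrating over $s$, letting $\eta\downarrow0$ and taking the supremum over $\phi$ yields $\int|f_1-f_0|\le8\Omega$.

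In general, the mean of $f\in\mathcal F_1$ exceeds its median by $\int_0^1\operatorname{sgn}(u-1/2)/\lambda_f(u)\,du$, and $\lambda_f\ge\|f\|_\infty$ by (2). Let $m_*=\min(\|f_0\|_\infty,\|f_1\|_\infty)$. Then $|1/\lambda_{f_1}-1/\lambda_{f_0}|\le|\log(I_{f_1}/I_{f_0})|/m_*$, so the medians differ by at most $|m_1-m_0|+\Omega/m_*$. Translating the density with the smaller supremum by $c$ changes it by at most $2m_*|c|$ in $L^1$. Aligning the medians in this way gives the result. $\square$

**Proof of Proposition 3.** 1. Let $r>0$ and $f_r=f(\cdot-r)$, and let $F$ be the distribution function of $f$. Put $w=(1-\sqrt{f_r/f})_+\circ F^{-1}$, so that $\int w^2\le\|\sqrt f-\sqrt{f_r}\|_2^2$. Since $\log F$ is concave, for $u\le1/2$ and $x=F^{-1}(u)$ we have
$$
\tfrac12\min\{1,r\lambda_f(u)\}\le1-e^{-r\lambda_f(u)}\le1-\frac{F(x-r)}{F(x)}=\frac1u\int_{-\infty}^x(f-f_r)\le\frac2u\int_0^uw.
$$
Hardy's inequality states that $\int_0^1(u^{-1}\int_0^uw)^2du\le4\int w^2$. Applying it here and to the reflected density gives $\Lambda_f(r)\le128\|\sqrt f-\sqrt{f_r}\|_2^2$.

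Let $T,T'$ be independent copies of $t^{\sf T}V^\circ$, and let $p=\mathbb Ef(\cdot-T)$. Kullback–Leibler divergence dominates squared Hellinger distance, so
$$
\mathcal M_f(t)=\mathbb E\,\mathrm{KL}\bigl(f(\cdot-T),p\bigr)\ge\tfrac12\mathbb E\bigl\|\sqrt{f(\cdot-T)}-\sqrt{f(\cdot-T')}\bigr\|_2^2\ge\frac{\mathbb E\Lambda_f(|T-T'|)}{256}.
$$
For $t\ne0$, the ratio $c=|T-T'|/\|t\|$ is at most $2K$. Therefore $\Lambda_f(c\|t\|)\ge c^2\Lambda_f(\|t\|)/(4K^2)$. Since $\mathbb Ec^2\ge2\lambda_{\min}(\Sigma^\circ)$, the claim follows.

2\. Centring $T$ and $T'$ does not affect $\mathcal M_f(t)$. For $\phi\in C_c^\infty(\mathbb R)$ and $\|t\|\le1$, the Donsker–Varadhan variational inequality and Taylor's theorem give
$$
\mathcal M_f(t)\ge\mathbb E\{T\phi(Y^*+T)\}-\log\mathbb Ee^{T'\phi(Y^*+T)}\ge\tfrac12t^{\sf T}\Sigma^\circ t\int(2\phi'-\phi^2)f-C\|t\|^3,
$$
where $C$ depends only on $\phi$ and $K$. Apply this to $(f_n,t_n)$, let $n\to\infty$, and take the supremum over $\phi$. $\square$

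**Proof of Proposition 4.** Let $q$ be the quantile function of $f_y$, and let $\mu=-I''$, a finite measure on $(0,1)$. Let $U$ be uniform on $(0,1)$ and independent of $V^\circ$, and put $Y^*=q(U)$ and $T=t^{\sf T}V^\circ$. Constants $C$ depend only on $d,\epsilon,K,L$. We may assume that $\beta\le1$.

*Step 1: a partition.* Let $\delta(u)=a^{1/4}\bar u^{3/4}$. Partition $[a,1/2]$ by points whose fourth roots are equally spaced, with spacing between $a^{1/4}/20$ and $a^{1/4}/10$. Reflect these points about $1/2$ and add two more, to obtain
$$
a/2=u_0<a=u_1<\dots<u_N=1-a<u_{N+1}=1-a/2.
$$
Write $\delta_m=\delta(u_m)$ and, for $1\le m\le N$, $\mathcal U_m=[u_{m-1},u_{m+1}]$. The two cells of $\mathcal U_m$ have lengths within universal factors of $\delta_m$. On $\mathcal U_m$, each of $u$, $1-u$ and $\delta(u)$ varies by at most a universal factor, and so does $I(u)$ by (2).

Choose smooth functions $\chi_1,\dots,\chi_N$ with values in $[0,1]$ such that $\chi_m$ is supported on $\mathcal U_m$, $|\chi_m''|\le C\delta_m^{-2}$, and $\chi=\sum_m\chi_m$ equals $1$ on $[a,1-a]$.

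For $\bar u\ge a/2$, the monotonicity of $\lambda$ gives $A\ge\bar u\lambda(u)^2/2$. Together with $r^2A\le La$ and (2), this shows that $rI(u)\le C\{a(a+\bar u)\}^{1/2}$ for all $u$. Suppose that $\bar u\ge a/2$ and $|q(v)-q(u)|\le2Kr$. Since $q'=1/I$, we obtain $|v-u|\le C\{a(\bar u+|v-u|)\}^{1/2}$, whence $|v-u|\le C(a\bar u)^{1/2}\le C\delta(u)$. There are therefore intervals $\mathcal N_m$, with $\mathcal U_m\subseteq\mathcal N_m\subseteq(0,1)$ and $|\mathcal N_m|\le C\delta_m$, such that
$$
|q(v)-q(u)|>2Kr\quad\text{whenever }u\in\mathcal U_m\text{ and }v\notin\mathcal N_m.\tag{8}
$$

For an open half-space $\mathcal H\subset\mathbb R\times\mathbb R^{d-1}$, let $\xi_{\mathcal H}(v)=\mathbb 1\{V(v)\in\mathcal K,\ (y(v),V(v))\in\mathcal H\}$. Define
$$
\zeta_m=\sup_{\mathcal H,\,\mathcal N}\Bigl|\int_{\mathcal N}\{\xi_{\mathcal H}(v)-\mathbb E\xi_{\mathcal H}(v)\}\,dv\Bigr|,
$$
where $\mathcal N$ ranges over subintervals of $\mathcal N_m$. We claim that
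$$
\mathbb E\zeta_m^2\le C\delta_m/n.\tag{9}
$$
If $n|\mathcal N_m|\le1$, this follows from $\zeta_m\le|\mathcal N_m|$. Otherwise, consider the independent points $(i,y_i,V_i)$ with $((i-1)/n,i/n)\subseteq\mathcal N_m$, of which there are at most $n|\mathcal N_m|$. Up to an error of $2/n$, each integral is $1/n$ times the centred number of these points in a set from a VC class whose index is bounded in terms of $d$. By symmetrisation and the entropy bound for Rademacher processes, the supremum of the centred counts has second moment at most $Cn|\mathcal N_m|$ (van der Vaart and Wellner, 1996, Sections 2.2, 2.3 and 2.6). Neither step requires identical distributions. This proves (9).

*Step 2: a lower bound on $D_u(y^t)$.* Fix $u\in\mathcal U_m$ and $\|t\|\le r$. Let $\rho(v,x)=x_+$ for $v\le u$, and $\rho(v,x)=(-x)_+$ for $v>u$. For any integrable $Z$ defined on the same space as $U$, (3) gives
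$$
D_u(Z)=\mathbb E\bigl[(u-\mathbb 1\{U\le u\})Z\bigr]+\min_b\mathbb E\rho(U,Z-b).\tag{10}
$$
Put $B(u)=\int_0^1(u-\mathbb 1\{v\le u\})V(v)\,dv$. Apply (10) to $y(U)+t^{\sf T}V(U)$ with the $V_i$ held fixed. As $\rho\ge0$, we get
$$
D_u(y^t)\ge D_u(y)+t^{\sf T}B(u)+\min_bR(b),
$$
where
$$
R(b)=\int_{\mathcal N_m}\mathbb 1\{V(v)\in\mathcal K\}\,\rho\bigl(v,y(v)+t^{\sf T}V(v)-b\bigr)\,dv.
$$
Since $y(\cdot)$ is non-decreasing, $R$ is non-increasing for $b\le y(u)-Kr$ and non-decreasing for $b\ge y(u)+Kr$. We may therefore restrict to $|b-y(u)|\le Kr$. The integrand then lies in $[0,2Kr]$. Writing it as an integral of level-set indicators, separately for $v\le u$ and $v>u$, gives $|R(b)-\mathbb ER(b)|\le4Kr\zeta_m$.

We next bound $\mathbb ER(b)$. The map $x\mapsto\mathbb E\rho(v,x+T-b)$ is convex, with right derivative $\mathbb P(x+T\ge b)-\mathbb 1\{v>u\}$. Let $c(v)=\mathbb P(q(v)+T\ge b)$ on $\mathcal N_m$, with $c=0$ to the left of $\mathcal N_m$ and $c=1$ to its right. The tangent inequality at $q(v)$ gives
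$$
\frac{\mathbb ER(b)}{1-\epsilon}\ge\int_{\mathcal N_m}\mathbb E\rho(v,q(v)+T-b)\,dv+\int_0^1\bigl(c(v)-\mathbb 1\{v>u\}\bigr)\{y(v)-q(v)\}\,dv.
$$
As before, the first integral is minimised at some $b$ with $|b-q(u)|\le Kr$. For such $b$, its integrand vanishes outside $\mathcal N_m$, by (8). By (10), the first integral is therefore at least $D_u(Y^*+T)-D_u(Y^*)$.

For the second integral, Proposition 1 gives $\int_0^1(y-q)=0$ and $\int_w^1(y-q)=D_w(y)-D_w(Y^*)\ge0$ for all $w$. Since $c$ is non-decreasing, $\int c\,(y-q)\ge0$. The second integral is thus at least $D_u(Y^*)-D_u(y)$.

Hence $\mathbb ER(b)\ge(1-\epsilon)\{D_u(Y^*+T)-D_u(y)\}$. Using $D_u(y)\ge D_u(Y^*)$ once more, we conclude that
$$
D_u(y^t)\ge(1-\epsilon)D_u(Y^*+T)+\epsilon D_u(Y^*)+t^{\sf T}B(u)-4Kr\zeta_m.\tag{11}
$$
This holds for every realisation of the $V_i$, all $u\in\mathcal U_m$ and all $\|t\|\le r$.

*Step 3: a smooth minorant of the random terms.* Define
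$$
\eta_m=\sup_{u\in\mathcal U_m}\|B(u)-B(u_m)\|+4K\zeta_m,\qquad g_t=\sum_{m=1}^N\{t^{\sf T}B(u_m)-r\eta_m\}\chi_m.
$$
Centring the $V_i$ does not change $B$, so Doob's inequality and (9) give $\mathbb E\eta_m^2\le C\sigma^2\delta_m/n$. Averaging (11) with weights $\chi_m(u)$ yields
$$
D_u(y^t)\ge(1-\epsilon)D_u(Y^*+T)+\epsilon D_u(Y^*)+g_t(u),\qquad a\le u\le1-a.\tag{12}
$$

On $[u_m,u_{m+1}]$ we have $|g_t''|\le Cr\omega_m\delta_m^{-2}$, where $\omega_m=\eta_m+\eta_{m+1}$ for $1\le m<N$, $\omega_0=\|B(a)\|+\eta_1$ and $\omega_N=\|B(1-a)\|+\eta_N$. Since $\mathbb E\|B(u)\|^2\le\sigma^2\bar u/n$ and $\delta(a)=a$, we have $\mathbb E\omega_m^2\le C\sigma^2\delta_m/n$ in all cases. Also, $I^2\delta^{-4}=a^{-2}(a/\bar u)\lambda^2$ and $I^2\delta^{-3}=a^{-1}(a/\bar u)^{1/4}\lambda^2$. Summing over the cells gives
$$
\begin{aligned}
\mathbb E\sup_{\|t\|\le r}\|Ig_t''\|_\infty^2&\le\frac{C\sigma^2r^2}n\int_{\bar u\ge a/2}\frac{I^2}{\delta^4}\le C\beta^2,\\
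\mathbb E\sup_{\|t\|\le r}\int(Ig_t'')^2&\le\frac{C\sigma^2r^2}n\int_{\bar u\ge a/2}\frac{I^2}{\delta^3}\le C\beta^2a.
\end{aligned}\tag{13}
$$

Now set $\alpha(v)=\int(u-\mathbb 1\{v\le u\})\chi(u)\,\mu(du)$. Then $-\alpha$ is the left derivative of $\int\Gamma(u,\cdot)\chi(u)\,\mu(du)$. This function is concave, lies between $0$ and $I$, and vanishes at $0$ and $1$. Hence $|\alpha|\le\lambda$ and $\int\alpha=0$. The rest of part 1 holds because $\alpha$ has distributional derivative $\chi\mu$.

By Fubini's theorem, $\Xi=\int\chi B\,d\mu$. Therefore
$$
\int g_t\,d\mu\ge t^{\sf T}\Xi-\mathcal R,\qquad\text{where }\ \mathcal R=2r\sum_m\eta_m\int\chi_m\,d\mu.
$$
For $\bar u\ge a/2$ we have $\delta(u)^{1/2}\le Ca^{1/8}\int_{a/4}^{\bar u}v^{-5/8}dv$. By (2), $\mu((v,1-v))\le\lambda(v)+\lambda(1-v)$ for $v<1/2$. Fubini's theorem and the Cauchy–Schwarz inequality give
$$
\mathbb E\mathcal R\le\frac{C\sigma r}{\sqrt n}\int_{\bar u\ge a/2}\delta^{1/2}d\mu\le\frac{C\sigma r}{\sqrt n}\int_{\bar v\ge a/4}\Bigl(\frac a{\bar v}\Bigr)^{1/8}\frac{\lambda(v)}{\bar v^{1/2}}\,dv\le\frac{C\sigma rA_*^{1/2}}{\sqrt n}=C\beta a.
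$$
By this bound, (13) and Markov's inequality, there is an event of probability at least $1-C\beta$ on which, for all $\|t\|\le r$,
$$
\|Ig_t''\|_\infty\le\frac\epsilon4,\qquad\int g_t\,d\mu-\frac2\epsilon\int(Ig_t'')^2\ge t^{\sf T}\Xi-a.\tag{14}
$$

*Step 4: from $D_u$ to $H$.* We work on this event. Let $p$ and $Q$ be the density and quantile function of $Y^*+T$, and put
$$
\kappa_1=\frac1{p\circ Q},\qquad\kappa_2=\frac{1-2Ig_t''/\epsilon}I,\qquad\kappa_3=\frac1I,\qquad\kappa=(1-\epsilon)\kappa_1+\frac\epsilon2\kappa_2+\frac\epsilon2\kappa_3.
$$
These functions are positive and finite almost everywhere. Restricting the last integral in (3) to $\{p>0\}$ shows that $D_u(Y^*+T)\ge\int\Gamma(u,\cdot)\kappa_1$. Moreover, $D_u(Y^*)=\int\Gamma(u,\cdot)/I$ and $g_t(u)=-\int\Gamma(u,\cdot)g_t''$. Thus (12) implies that
$$
D_u(y^t)\ge\int_0^1\Gamma(u,v)\kappa(v)\,dv>0,\qquad a\le u\le1-a.\tag{15}
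$$
In particular, $y^t$ is non-constant. Let $G$ be its empirical distribution function, and let $\hat I=I_{f_{y^t}}$.

Let $I^\flat$ agree with $\hat I$ on $[a,1-a]$, vanish at $0$ and $1$, and be affine on $[0,a]$ and on $[1-a,1]$. Then $I^\flat\le\hat I$, and $I^\flat$ is concave. So $I^\flat=\int\Gamma(u,\cdot)\mu^\flat(du)$ for a measure $\mu^\flat$ on $[a,1-a]$. By (2), $\hat I(v)/I^\flat(v)\le4a/(3\bar v)$ when $\bar v<a$, and hence
$$
0\le\int\log(\hat I/I^\flat)\le4a.\tag{16}
$$
By Proposition 1, (3) and (15),
$$
1\ge\int_{\mathbb R}I^\flat(G(x))\,dx=\int D_u(y^t)\,\mu^\flat(du)\ge\int_0^1I^\flat\kappa.
$$
Apply $x-1\ge\log x$ to $I^\flat\kappa_1$ and $I^\flat\kappa_2$, and $x-1\ge\log x+\gamma(|\log x|)$ to $I^\flat\kappa_3$. This gives
$$
-\int\log I^\flat\ge(1-\epsilon)\int\log\kappa_1+\frac\epsilon2\int\log\kappa_2+\frac\epsilon2\int\log\kappa_3+\frac\epsilon2\int\gamma\bigl(|\log(I^\flat/I)|\bigr).
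$$
By (16), the left side is at most $H(y^t)+4a$. On the right, $\int\log\kappa_1=H(y)+\mathcal M(t)$ and $\int\log\kappa_3=H(y)$. Since $\log(1+x)\ge x-x^2$ for $|x|\le1/2$, and $-\int Ig_t''=\int g_t\,d\mu$, (14) gives
$$
\frac\epsilon2\int\log\kappa_2\ge\frac\epsilon2H(y)+t^{\sf T}\Xi-a.
$$
Finally, $\gamma$ is convex, increasing and $1$-Lipschitz. By Jensen's inequality and (16), the last integral on the right is at least $\gamma(\Omega(f_y,f_{y^t}))-4a$. Collecting terms proves (4). $\square$

**Proof of Theorem 5.** Let $c_1=\epsilon c_0/14$. For each integer $k\ge0$ such that $l_k=2^kM\sigma^2/n\le1/4$, define $r_k$ by $\Lambda(r_k)=l_k$, and put $a_k=c_1l_k$. We apply Proposition 4 with $r=r_k$ and $a=a_k$.

We have $r_k\lambda(u)\le1$ whenever $\bar u\ge2l_k$, since otherwise the monotonicity of $\lambda$ would give $\Lambda(r_k)\ge2l_k$. By (2), it follows that $r_kI(u)\le4l_k$ when $\bar u\le2l_k$. Hence $r_k\lambda(u)\le16/c_1$ for $\bar u\ge a_k/4$, and
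$$
r_k^2A\le(16/c_1)^2\Lambda(r_k)=La_k,\qquad\text{where }L=256c_1^{-3}.
$$
Therefore $\beta\le C(2^kM)^{-1/2}$. Part 1 of Proposition 4 gives $\mathbb E\|\Xi\|^2\le\sigma^2n^{-1}\int\alpha^2\le2\sigma^2A/n$, so also $\mathbb P(r_k\|\Xi\|>a_k)\le C(2^kM)^{-1/2}$. Summing over $k$, we find that with probability at least $1-CM^{-1/2}$, for all such $k$ and all $\|t\|\le r_k$,
$$
H(y^t)-H(y)\ge(1-\epsilon)\mathcal M(t)+\frac\epsilon2\gamma\bigl(\Omega(f_y,f_{y^t})\bigr)-7a_k.
$$
Given $t$ with $\Lambda(\|t\|)\le1/8$, take the least $k$ with $\|t\|\le r_k$. This exists because the largest $l_k$ exceeds $1/8$. If $k=0$, then $7a_k\le M\sigma^2/n$. Otherwise, $7a_k\le14c_1\Lambda(\|t\|)\le\epsilon\mathcal M(t)$, by Proposition 3. $\square$

**Proof of Theorem 6.** We first record two facts that are also needed for Theorem 7. Almost surely, $\tilde f_j\to f_j^*$ in $L^1$ and pointwise in the interior of the support of $f_j^*$ (Dümbgen, Samworth and Schuhmacher, 2011, Theorem 2.15). By concavity of the logarithms, the latter convergence is locally uniform. Hence, almost surely,
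$$
I_{\tilde f_j}\to I_{f_j^*}\ \text{ on }(0,1),\qquad\|\tilde f_j\|_\infty=O(1).\tag{17}
$$
Secondly, uniform order statistics satisfy
$$
\max_{i\le n}\frac{nU_{(i)}}i=O_p(1),\qquad\max_{i\le n/2}\frac i{n(U_{(2i)}-U_{(i)})}=O_p(1).\tag{18}
$$
This follows from their representation by sums of exponential variables and the strong law of large numbers.

Replacing $b_n$ by $\min(b_n,n)$, we may assume that $\nu_n\to0$. Let $v_j=\operatorname{Var}(S_j)\in(0,\infty]$. The difference $v_j-\operatorname{Var}(f_j^*)$ is twice the integral over $x$ of the left side of (6). It is therefore non-negative, and vanishes only if $P_j$ has density $f_j^*$. The Cramér–Rao inequality gives $J(f_j^*)\operatorname{Var}(f_j^*)\ge1$, with equality only for Gaussian $f_j^*$. Thus $J(f_j^*)v_j\ge1$, strictly so unless $P_j$ is Gaussian.

Take $\mathcal K=[-K_0,K_0]^{d-1}$, and let $v_k^\circ=\operatorname{Var}(S_k\mid|S_k|\le K_0)$, which tends to $v_k$ as $K_0\to\infty$. Since at most one source is Gaussian, we can choose finite $J_j'<J(f_j^*)$, a small $\epsilon$ and a large $K_0$ such that $\mathbb P(\max_k|S_k|\le K_0)\ge1-\epsilon$ and
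$$
c_{jk}:=(1-3\epsilon)J_j'v_k^\circ>0,\qquad c_{jk}c_{kj}>1\qquad(j\ne k).
$$

For each $j$, let $\mathbf y_j=(s_{ij})_{i\le n}$ and take $V_i=(s_{ik})_{k\ne j}$. By (5), $(\hat w_j^{\sf T}\mathbf x_i)_{i\le n}=\mathbf y_j^{\hat\theta_j}$, and $\hat f_j$ is the projection of this sample. Comparing the likelihoods at $\hat W$ and $W^0$ gives
$$
\sum_j\bigl\{H(\mathbf y_j^{\hat\theta_j})-H(\mathbf y_j)\bigr\}\le\log|\det(\mathbf I+\hat\Theta)|=-\frac12\sum_{j\ne k}\hat\theta_{jk}\hat\theta_{kj}+O(\|\hat\Theta\|^3).\tag{19}
$$

We apply Theorem 5 separately for each $j$, conditionally on $\mathbf y_j$ and on the event $\{\max_i\|V_i\|\le b_n\}$, whose probability tends to one. Under this conditioning the $V_i$ remain independent and identically distributed, also after sorting $\mathbf y_j$. For large $n$, the law of $V^\circ$ is unchanged, $\Sigma^\circ=\operatorname{diag}(v_k^\circ:k\ne j)$, and we may take $\sigma^2=1+2n\nu_n^2=O(n\nu_n^2)$. By (5) and (17), $\Lambda_{\tilde f_j}(\|\hat\theta_j\|)\to0$, so the theorem applies at $t=\hat\theta_j$.

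Write $\mathcal M_j=\mathcal M_{\tilde f_j}(\hat\theta_j)$. By part 2 of Proposition 3, almost surely $(1-3\epsilon)\mathcal M_j\ge\frac12\sum_{k\ne j}c_{jk}\hat\theta_{jk}^2$ for large $n$. Theorem 5 and (19) now yield
$$
\sum_j\Bigl\{\epsilon\mathcal M_j+\frac\epsilon2\gamma\bigl(\Omega(\tilde f_j,\hat f_j)\bigr)\Bigr\}+\frac12\sum_{j\ne k}\bigl(c_{jk}\hat\theta_{jk}^2+\hat\theta_{jk}\hat\theta_{kj}\bigr)\le O_p(\nu_n^2)+o_p(1)\|\hat\Theta\|^2.
$$
The quadratic form is positive definite because $c_{jk}c_{kj}>1$. Consequently,
$$
\|\hat\Theta\|=O_p(\nu_n),\qquad\Omega(\tilde f_j,\hat f_j)=O_p(\nu_n),\qquad\mathcal M_j=O_p(\nu_n^2).\tag{20}
$$
The means of $\hat f_j$ and $\tilde f_j$ differ by $n^{-1}\sum_i\hat\theta_j^{\sf T}V_i=O_p(\nu_n)$, so Proposition 2 completes the proof of part 1. If $J(f_j^*)=\infty$, Proposition 3 gives $\|\hat\theta_j\|^2=o(1)\mathcal M_j$ almost surely, which proves part 2.

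For part 3, we may assume that the edge $x_0$ is on the left. Let $Y_{(i)}$ be the order statistics of $\mathbf y_j$, and $G$ its empirical distribution function. Let $\tilde F$ and $\tilde I$ be the distribution and density quantile functions of $\tilde f_j$. The quantile function of $P_j$ is at most $x_0+Cu$ for $u\le3/4$, so (18) gives $\max_{i\le n/2}n(Y_{(i)}-x_0)/i=O_p(1)$.

By (7), the knot $\tau_1$ of $\tilde f_j$ equals $Y_{(i)}$, where $i=nG(\tau_1-)+1\le2n\tilde F(\tau_1)$. Put $w=\min\{\tilde F(\tau_1),1/4\}$. Then
$$
\frac1w\int_0^w\frac1{\tilde I}\le\frac{\tilde F^{-1}(w)-x_0}w=O_p(1).
$$
Here we used the bound on the order statistics when $w<1/4$, and the convergence of $\tilde F^{-1}(1/4)$ when $w=1/4$.

The function $\tilde I$ is affine on $[0,w]$, and by (17) it is eventually bounded by a constant $C_1$. So $\tilde I(wv)\le\tilde I(0+)+C_1v$ for $v\in(0,1)$, and the left side above is at least $C_1^{-1}\log\{1+C_1/\tilde I(0+)\}$. Hence $1/\tilde I(0+)=O_p(1)$.

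Since $\tilde I\ge\tilde I(0+)/2$ on $(0,1/2]$, we have $\Lambda_{\tilde f_j}(r)\ge\frac12\min\{1,r\tilde I(0+)\}$. On the other hand, (20) and Proposition 3 give $\Lambda_{\tilde f_j}(\|\hat\theta_j\|)=O_p(\nu_n^2)$. Part 3 follows. $\square$

**Proof of Theorem 7.** In the first three steps we fix $j$. Write $f=f_j$, $\varphi=\varphi_j$, $I_0=I_f$, $\lambda_0=\lambda_f$ and $\Delta=(\Delta_{jk})_{k\ne j}$. Let $Y_i=s_{ij}$, $V_i=(s_{ik})_{k\ne j}$ and $y=(Y_i)_{i\le n}$. We use the notation of Section 2.3 conditionally on $y$, sorting the pairs $(Y_i,V_i)$ by their first coordinates where required. Thus $I$ and $\lambda$ refer to $\tilde f_j$, whose distribution function we denote by $\tilde F$.

*Step 1: an envelope.* Let $\tau=Y_{(i)}$ be a knot of $\tilde f_j$ with $i\le n/8$, and let $x=Y_{(2i)}$. By (6), with equality at $\tau$, we have $\int_\tau^x\tilde F\le2i(x-\tau)/n$. Hence $\tilde F((\tau+x)/2)\le4i/n\le1/2$. By (2), $\tilde f_j\ge\tilde f_j(\tau)/2$ on $[\tau,(\tau+x)/2]$. Representing the $Y_{(i)}$ through uniform order statistics, we obtain
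$$
\tilde f_j(\tau)\le\frac{16i}{n(Y_{(2i)}-Y_{(i)})}\le\frac{16i\,\sup_{v\le U_{(2i)}}I_0(v)}{n(U_{(2i)}-U_{(i)})}\le O_p(1)\,I_0(i/n).
$$
The last bound is uniform over these knots, by (2) and (18).

Let $\iota(u)=1/n+(1-2/n)u$. By (7), $u=\tilde F(\tau)$ lies in $[(i-1)/n,i/n]$, so (2) gives $I(u)\le O_p(1)I_0(\iota(u))$. The same bound holds at knots among the largest $n/8$ observations, by symmetry, and at the remaining knots, by (17). Since $I$ is affine between the values $\tilde F(\tau)$ and $I_0\circ\iota$ is concave, the bound holds uniformly in $u\in(0,1)$.

Fix $\epsilon\in(0,1/3)$ and put $a=\epsilon/n$. Another application of (2) gives
$$
\lambda(u)\le C_n\lambda_0(u)\quad\text{for }\bar u\ge a/4,\qquad\text{where }C_n=O_p(1).\tag{21}
$$
Since $J_j<\infty$, we have $I_0(0+)=I_0(1-)=0$ and $\int I_0'^2=J_j$. Hardy's inequality shows that $\lambda_0\in L^2(0,1)$. Therefore $A=O_p(1)$ and, by dominated convergence, $A_*=o_p(1)$.

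*Step 2: a lower expansion.* We first show that $\int(\alpha+I_0')^2=o_p(1)$. By (21) and part 1 of Proposition 4, $|\alpha|\le C_n\lambda_0$ on all of $(0,1)$. Thus
$$
\int_{\bar u<\eta}(\alpha+I_0')^2\le(C_n+1)^2\int_{\bar u<\eta}\lambda_0^2,
$$
and the last integral tends to zero as $\eta\downarrow0$. For fixed $\eta$ and large $n$, we have $\alpha=c_n-I'$ almost everywhere on $[\eta,1-\eta]$, with a constant $c_n$ not depending on $\eta$. By (17) and concavity, $I'\to I_0'$ boundedly and almost everywhere on this interval. The identity $\int(\alpha+I_0')=0$ then forces $c_n=o_p(1)$, and the assertion follows.

Since $\varphi$ is non-decreasing, $\varphi(y(\cdot))$ is the empirical quantile function of the square-integrable variables $\varphi(Y_i)$. It therefore converges almost surely in $L^2(0,1)$ to their quantile function, which is $-I_0'$. As $\mathbb EV=0$,
$$
\mathbb E\bigl(\|\sqrt n\,\Xi-\Delta\|^2\bigm|y\bigr)\le(d-1)\int_0^1\{\alpha(v)-\varphi(y(v))\}^2dv=o_p(1).
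$$

Fix $M>0$, and apply Proposition 4 with $r=M/\sqrt n$ and $\mathcal K$ a large cube. We have $r^2A/a=O_p(1)$, so its hypothesis holds with arbitrarily high probability for a large fixed $L$. Also $\beta=\sigma MA_*^{1/2}/\epsilon=o_p(1)$. Hence (4) holds with probability tending to one. By Proposition 3, uniformly in $\|\vartheta\|\le M$,
$$
n\{H(y^{\vartheta/\sqrt n})-H(y)\}\ge\vartheta^{\sf T}\Delta+\tfrac12(1-\epsilon)J_j\,\vartheta^{\sf T}\Sigma^\circ\vartheta-6\epsilon-o_p(1).
$$
We may take $\epsilon$ arbitrarily small and $\Sigma^\circ$ arbitrarily close to the identity. Thus, uniformly on bounded sets,
$$
n\{H(y^{\vartheta/\sqrt n})-H(y)\}\ge\vartheta^{\sf T}\Delta+\tfrac12J_j\|\vartheta\|^2-o_p(1).\tag{22}
$$

*Step 3: the matching upper bound.* The function $\sqrt f$ has a square-integrable derivative. So $|s|^{-1}\|\sqrt{f(\cdot-s)}-\sqrt f-s\varphi\sqrt f/2\|_2$ is bounded, and tends to zero as $s\to0$. By dominated convergence, the family of laws of $(Y_1+t^{\sf T}V_1,V_1)$ is differentiable in quadratic mean at $t=0$, with score $\varphi(Y_1)V_1$.

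Fix $\vartheta$ and let $t=\vartheta/\sqrt n$. By local asymptotic normality (van der Vaart, 1998, Theorem 7.2 and Example 6.5), the law of $(Y_i+t^{\sf T}V_i,V_i)_{i\le n}$ is contiguous to that of $(Y_i,V_i)_{i\le n}$, and
$$
\sum_{i=1}^n\log\frac{f(Y_i+t^{\sf T}V_i)}{f(Y_i)}=-\vartheta^{\sf T}\Delta-\tfrac12J_j\|\vartheta\|^2+o_p(1).
$$
With $\mathcal E(z)=nH(z)+\sum_i\log f(z_i)$, inequality (22) at $\vartheta$ therefore says that $\mathcal E(y^t)\ge\mathcal E(y)-o_p(1)$.

Applying this at $-\vartheta$ gives $\mathbb P\{\mathcal E(y^{-t})<\mathcal E(y)-\eta\}\to0$ for each $\eta>0$. By contiguity, this remains true when each $Y_i$ is replaced by $Y_i+t^{\sf T}V_i$. That is, $\mathbb P\{\mathcal E(y)<\mathcal E(y^t)-\eta\}\to0$. Hence, for each fixed $\vartheta$, the two sides of (22) differ by $o_p(1)$.

*Step 4: conclusion.* For a $d\times d$ matrix $\vartheta$ with zero diagonal, let $\vartheta_j=(\vartheta_{jk})_{k\ne j}$, and define
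$$
\begin{aligned}
\mathbb M_n(\vartheta)&=n\sum_j\bigl\{H(\mathbf y_j^{\vartheta_j/\sqrt n})-H(\mathbf y_j)\bigr\}-n\log|\det(\mathbf I+\vartheta/\sqrt n)|,\\
\mathbb Q_n(\vartheta)&=\sum_{j\ne k}\bigl(\vartheta_{jk}\Delta_{jk}+\tfrac12J_j\vartheta_{jk}^2+\tfrac12\vartheta_{jk}\vartheta_{kj}\bigr).
\end{aligned}
$$
The matrix $\hat\vartheta=\sqrt n\,\hat\Theta$ minimises $\mathbb M_n$, and is $O_p(1)$ by Theorem 6. For any fixed finite set $\mathcal G$ of such matrices, Steps 2 and 3 give
$$
\mathbb Q_n(\hat\vartheta)-o_p(1)\le\mathbb M_n(\hat\vartheta)\le\min_{\mathcal G}\mathbb M_n=\min_{\mathcal G}\mathbb Q_n+o_p(1).
$$
The Hessian of $\mathbb Q_n$ is block diagonal, with blocks $\mathbf J_{jk}$. It is positive definite because $J_jJ_k>1$, and the minimiser of $\mathbb Q_n$ is $O_p(1)$. Taking $\mathcal G$ to be a fine net of a large ball shows that $\mathbb Q_n(\hat\vartheta)$ and $\mathbb M_n(\hat\vartheta)$ both equal $\min\mathbb Q_n+o_p(1)$. Thus $\hat\vartheta=\operatorname{argmin}\mathbb Q_n+o_p(1)$, which is the stated expansion.

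We have $\mathbb E\varphi_j(S_j)=\mathbb ES_j=0$ and $\mathbb E\{S_j\varphi_j(S_j)\}=1$. The pair $(\Delta_{jk},\Delta_{kj})$ therefore has covariance matrix $\mathbf J_{jk}$, and different pairs are uncorrelated. The central limit theorem gives the normal limit. It also gives the chi-squared limit, since the likelihood ratio statistic is $-2\mathbb M_n(\hat\vartheta)=-2\min\mathbb Q_n+o_p(1)$.

Finally, consider the submodel with known densities and
$$
W=\prod_{j\ne k}(\mathbf I+\theta_{jk}e_je_k^{\sf T})\,W^0=\{\mathbf I+\Theta+O(\|\Theta\|^2)\}W^0,
$$
where $e_1,\dots,e_d$ are the standard basis vectors and the product is taken in any fixed order. Each factor is a shear, and so acts isometrically and strongly continuously on $L^2(\mathbb R^d)$. By Step 3, its action on the square root of the density of $S$ is differentiable at zero. The submodel is therefore differentiable in quadratic mean, with scores $-\varphi_j(S_j)S_k$ and information blocks $\mathbf J_{jk}$. Our expansion shows that $\hat\Theta$ is asymptotically linear with the efficient influence function of this submodel. It is therefore regular and efficient there (van der Vaart, 1998, Lemma 8.14). $\square$
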